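\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bg}{\mathbf{\Gamma}}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\N}{\mathcal N}
\newcommand{\up}{\bar{\mathcal A}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ee}{\mathbf e}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\SL}{SL}
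\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{Generalized quantum cluster structures on $U_q(\sll_n)$,\\ the Drinfeld double and punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quantum group $U_q(\sll_n)$ is a generalized quantum upper cluster algebra. The same holds for the quantum moduli algebra of $\SL_n$-local systems on a surface with punctures and marked boundary points, for every aperiodic choice of Belavin--Drinfeld triples at the marked points. The once-punctured bigon gives the quantized Drinfeld doubles of $\SL_n$.
\end{abstract}

\tableofcontents

\section{Introduction}
This article belongs to the program of Gekhtman, Shapiro and Vainshtein~\cite{conj}, which attaches cluster structures to the Poisson brackets of the Belavin--Drinfeld classification~\cite{bd}. On the Drinfeld double and on the dual group of $\SL_n$, the program has produced \emph{generalized} cluster structures, in which one exchange relation has $n+1$ terms. Since $U_q(\sll_n)$ quantizes the dual group, one is led to the following question:
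\begin{quote}
\emph{Are $U_q(\sll_n)$ and the quantized Drinfeld doubles of $\SL_n$ generalized quantum upper cluster algebras?}
\end{quote}
The weaker problem of embedding $U_q(\sll_n)$ into a quantum cluster $\mathcal A$-algebra of Berenstein and Zelevinsky~\cite{bz} was raised by Schrader and Shapiro~\cite{ss} and by Voloshyn~\cite{v}. We answer the question affirmatively, and we show that both algebras are the first cases of a theorem about all punctured surfaces.

\paragraph{Progress on the problem.} The closest earlier results are the following.
\begin{itemize}
\item At $q=1$, generalized cluster structures on $D(\SL_n)$ and on the model $\SL_n^\dagger$ of the dual group were found in~\cite{double} for the standard bracket. They were extended to aperiodic oriented pairs of triples on the double in~\cite{v}, and to all triples on $\SL_n^\dagger$ in~\cite{gv}. For the groups themselves and for rectangular matrices, see~\cite{unified,es,lv}.
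\item For the standard $R$-matrix, quantum matrices and $\OO_q(G)$ are ordinary quantum upper cluster algebras~\cite{gy,qy}. These two theorems are our starting point.
\item Quantum groups embed into cluster $\mathcal X$-algebras of a punctured disk~\cite{ss,ip,gs}. The image is a proper subalgebra, described by means of a Weyl group action~\cite{gs,shen}.
\item Cluster structures on skein and moduli algebras are studied in~\cite{muller,ios,chw,io}. For $n=2$, generalized exchange relations at orbifold points and holes appear in~\cite{cs,cm}.
\end{itemize}

\paragraph{Marked surfaces and Belavin--Drinfeld triples.} Fix $n\geq2$. A \emph{BD triple} $\bg=(\Gamma_1,\Gamma_2,\gamma)$ is a nilpotent isometry $\gamma:\Gamma_1\to\Gamma_2$ between subsets of the set $\Pi$ of simple roots. We put $k_\bg:=|\Pi\setminus\Gamma_1|$ and let $\mathcal H_\bg\subset\SL_n$ be the largest subtorus of the diagonal torus on which $\alpha=\gamma(\alpha)$ for all $\alpha\in\Gamma_1$. Every triple comes with an arbitrary choice of the Cartan part of its $r$-matrix.

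A \emph{marked surface} $S$ is a compact connected oriented surface with a nonempty finite set of marked points on its boundary; we exclude the disk with one marked point. Boundary circles without marked points are called \emph{punctures}. Choose a triple $\bg^v$ of type $A_{n-1}$ at each marked point $v$. Fock and Rosly~\cite{fr} attach to these data a Poisson bracket on the variety of $\SL_n$-local systems trivialized at the marked points. Its quantization is the \emph{moduli algebra} $\LL(S,\bg)$, recalled in Section~\ref{s:moduli}. We call $\bg=(\bg^v)$ \emph{aperiodic} if $\gamma_{v_m}\cdots\gamma_{v_1}$ is nilpotent whenever $v_1,\dots,v_m$ are the consecutive marked points of a boundary circle. There is no condition at the punctures, and no orientation condition on the triples.

\paragraph{Main results and the outline of the paper.} Throughout, $q$ is generic, and $U_q(\sll_n)$ contains the elements $K_\lambda$ for all weights $\lambda$. Seeds and their strings are defined in Section~\ref{s:seeds}.

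\begin{theorem}\label{t:uq}
There is a generalized quantum seed in $U_q(\sll_n)$ such that
\begin{enumerate}[(i)]
\item it has $(n-1)^2$ mutable variables, and its frozen variables are scalar multiples of $K_{-\omega_1},\dots,K_{-\omega_{n-1}}$;
\item its only nontrivial string is $(1,c_1,\dots,c_{n-1},1)$, where $c_r$ is a suitably normalized Casimir element attached to the $r$th fundamental representation;
\item its upper cluster algebra, with the frozen variables inverted, equals $U_q(\sll_n)$.
\end{enumerate}
\end{theorem}

An embedding into an ordinary quantum upper cluster algebra follows at once (Remark~\ref{r:unfold}). Our general result is the following.

\begin{theorem}\label{t:main}
Let $S$ be a marked surface with $p$ punctures, and let $\bg$ be aperiodic. There is a generalized quantum seed $\Sigma$ in $\LL(S,\bg)$ such that
\begin{enumerate}[(i)]
\item it has $\sum_v k_{\bg^v}$ frozen and $p(n-1)$ isolated variables, and its exchange matrix has full rank;
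\item it has one nontrivial string $(1,c_1,\dots,c_{n-1},1)$ for each puncture, where the $c_r$ are scalar multiples of the quantum traces of the monodromy in the fundamental representations;
\item $\LL(S,\bg)=\up(\Sigma)$, with no frozen variable inverted;
\item the torus $\prod_v\mathcal H_{\bg^v}$ induces a global toric action of maximal rank.
\end{enumerate}
\end{theorem}

The once-punctured monogon and bigon give quantum versions of the main theorems of~\cite{gv} and~\cite{v} for $\SL_n$.

\begin{corollary}\label{c:main}
The quantized coordinate ring of $\SL_n^\dagger$ is a generalized quantum upper cluster algebra for every BD triple. So is the quantized coordinate ring of $D(\SL_n)$ for every pair $(\bg^r,\bg^c)$, oriented or not, for which $\gamma_c^{-1}w_0\gamma_rw_0$ is nilpotent.
\end{corollary}

In Sections~\ref{s:descr} and~\ref{s:complete} we prove that an aperiodic BD twist of a suitable generalized quantum upper cluster algebra is again one (Theorem~\ref{t:twist}). Section~\ref{s:uq} treats a single puncture and proves Theorem~\ref{t:uq}. Section~\ref{s:surf} proves Theorem~\ref{t:main}, and Section~\ref{s:ex} contains examples.

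\paragraph{A rough description of the initial extended seed.} The algebra of the punctured monogon is a quotient of a twist of quantum $n\times n$ matrices, by a triple that sends column roots to row roots. This triple is periodic. It becomes aperiodic when the last row of the matrix is deleted, so the first $n-1$ rows generate an ordinary quantum upper cluster algebra. One of its frozen variables, $\varphi$, quantizes a Krylov determinant, which is the function $\varphi_{11}$ of~\cite{double} up to conventions. We adjoin the Casimirs and show that restoring the last row amounts to unfreezing $\varphi$. All other surfaces and triples are then reached by aperiodic twists.

The proofs use no determinantal identities. A monomial in our quantum tori is determined by its weight and its commutation relations, and this forces the exchange relations to have the required form.

\paragraph{Future work.} We do not decide whether the cluster variables generate these upper cluster algebras, and we do not treat periodic data at the marked points. We also do not compare the specializations of our seeds at $q=1$ with the explicit seeds of~\cite{double,v,gv}.

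\section{Background}
The ground field $\K$ is an algebraically closed subfield of the field of Puiseux series in $\hbar$ that contains $\mathbb C$ and the powers $q^a:=e^{a\hbar}$ that occur. If the Cartan parts of the $r$-matrices are rational, one may take $\K=\overline{\mathbb C(q)}$.

\subsection{Generalized quantum cluster structures}\label{s:seeds}
\paragraph{Seeds.} Let $\A$ be a polynomial ring over $\K$. Its generators are the \emph{isolated variables}; we do not count them as frozen. Let $M$ be a lattice with a skew-symmetric form $\Lambda$. The quantum torus $\T$ is the $\A$-algebra with basis $x^m$, $m\in M$, and product $x^mx^{m'}=q^{\Lambda(m,m')/2}x^{m+m'}$. A \emph{seed} $\Sigma$ consists of the following data:
\begin{itemize}
\item a basis $(e_i)$ of $M$ with dual basis $(\nu_i)$, each variable $x_i:=x^{e_i}$ being declared mutable or frozen;
\item for each mutable $k$, a vector $b_k\in M$ such that $\Lambda(b_k,\cdot)=2\nu_k$;
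\item for each mutable $k$, a \emph{string} $p_k(t)=\sum_{r=0}^{d_k}p_{kr}t^r\in\A[t]$ with $d_k\geq1$ and $p_{k0}=p_{kd_k}=1$.
\end{itemize}
A string is \emph{trivial} if $d_k=1$. Put $y_k:=x^{b_k}$ and $b_{ik}:=\nu_i(b_k)$. The exchange matrix $(b_{ik})$ automatically has full rank and a skew-symmetric principal part. We also write $\nu_i$ for the valuation on the skew field of $\T$ given by the lowest power of $x_i$.

\paragraph{Mutations.} The mutation in direction $k$ replaces $x_k$ by
\begin{equation}\label{eq:exch}
x_k':=\sum_{r=0}^{d_k}p_{kr}\,x^{-e_k+r[b_k]_++(d_k-r)[-b_k]_+}=p_k(qy_k)\,x^{-e_k+d_k[-b_k]_+}.
\end{equation}
It reverses the string $p_k$, changes the sign of $b_{ij}$ if $k\in\{i,j\}$, and adds $d_k([b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+)$ to the other entries. As in~\cite{bz,bcdx}, the result is a seed and mutation is an involution. The \emph{upper cluster algebra} $\up(\Sigma)$ consists of the elements that, in every seed mutation equivalent to $\Sigma$, are Laurent polynomials over $\A$ with nonnegative powers of the frozen variables.

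\paragraph{Upper bounds.} Let $\T[k]\subset\T$ be the $\A$-subalgebra generated by $x_k'$ and the $x^m$ with $\nu_k(m)\geq0$. It depends on $b_k$ and $p_k$, but not on the basis $(e_i)$. Comparing the components of each $\nu_k$-degree, we see that $\T[k]=\T\cap\T'$, where $\T'$ is the mutated torus. The next lemma describes such rings without reference to a torus.

\begin{lemma}\label{l:local}
Let $\B$ be a domain graded by a lattice of weights, whose nonzero homogeneous elements form an Ore set, and let $\F$ be the localization at this set. Let $\B=\bigoplus_{l\in\mathbb Z}\B_l$ be a second grading, compatible with the first. Let $\nu$ be the lowest degree valuation on $\F$, and $\OO:=\{f\in\F\mid\nu(f)\geq0\}$. Suppose that $t\in\B_1$ and $y\in\B_0$ are homogeneous units, $\wt y\neq0$, and $yf=q^{2l}fy$ for $f\in\B_l$. Let $p$ be a polynomial with $p(0)=1$, whose coefficients are central of weight and degree zero. Then for $\xi:=p(y)t^{-1}$,
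\[
\B\cap\OO[\xi]=\B_{\geq0}\oplus\bigoplus_{l>0}\B_0\,\xi^l .
\]
\end{lemma}
\begin{proof}
Let $\F_0$ be the localization of $\B_0$ at its nonzero homogeneous elements. Then $\F$ embeds into the skew Laurent series ring $\F_0((t))$. The element $\xi$ normalizes $\F_0$, and $t\xi,\xi t\in\F_0$. Hence the series whose term of degree $-l$ lies in $\F_0\xi^l$ for all $l>0$ form a ring, and this ring contains $\OO[\xi]$. Now $\xi^l=p_l(y)t^{-l}$ for a polynomial $p_l$ with $p_l(0)=1$. Order the weights so that $\wt y>0$. If $g\in\F_0$ and $gp_l(y)\in\B_0$, then the lowest weight component of $g$ lies in $\B_0$. Subtracting it and repeating, we get $g\in\B_0$.
\end{proof}

The following statement is due to~\cite{bz} for trivial strings; see~\cite{bcdx} for strings with scalar coefficients. We give a proof because our coefficients are variables.

\begin{proposition}\label{p:bound}
The algebra $\up(\Sigma)$ consists of the $f\in\T$ such that $f\in\T[k]$ for all mutable $k$ and $\nu_j(f)\geq0$ for all frozen $j$.
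\end{proposition}
\begin{proof}
We show that this set does not change under the mutation in direction $k$. Let $j\neq k$. The lowest term of $x_k'$ with respect to $\nu_j$ has degree zero. It equals $x_k'$ if $b_{jk}=0$, and $x^{-e_k+d_k[\mp b_k]_+}$ if $\pm b_{jk}>0$. In either case the lowest terms of the monomials of $\T'$ are linearly independent. So both seeds define the same valuation $\nu_j$.

Let $j\neq k$ be mutable. Grade $\T$ and $\T'$ by $M/(M\cap\mathbb Qb_k)$. They have the same localization $\F$ and the same ring $\OO_j=\{\nu_j\geq0\}$. By the mutation rule, the lowest term of $y_j'$ is $y_j$. Therefore $\xi_j:=p_j(qy_j)x_j^{-1}$ differs from $p_j(qy_j')x_j^{-1}$ by an element of $\OO_j$. Lemma~\ref{l:local} gives $\T[j]=\T\cap\OO_j[\xi_j]$ and $\T'[j]=\T'\cap\OO_j[\xi_j]$. For both seeds, the intersection over the mutable indices is thus $\T\cap\T'\cap\bigcap_{j\neq k}\OO_j[\xi_j]$.
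\end{proof}

In particular, all cluster variables lie in $A=\up(\Sigma)$, the localization $A_\loc$ at the frozen variables is $\bigcap_k\T[k]$, and disjoint unions of seeds correspond to tensor products.

\paragraph{Rigidity.} We call a grading $\wt$ of $M$ \emph{maximal} if the vectors $b_k$ span its kernel over $\mathbb Q$. This means that it defines a global toric action whose rank is the number of frozen variables, a property preserved by mutations. Since $\Lambda(b_k,\cdot)=2\nu_k$, for a maximal grading
\begin{equation}\label{eq:rigid}
m\in M\text{ is determined by }\wt m\text{ and the numbers }\Lambda(m,e_k),\ k\text{ mutable}.
\end{equation}

\subsection{Quantum groups and Belavin--Drinfeld twists}
Let $\mathfrak g$ be a direct sum of Lie algebras $\gl_m$ and $\sll_m$, with weight lattice $P$ and simple roots $\Pi$ of square length $2$. Let $U=U_q(\mathfrak g)$. All modules are sums of finite-dimensional modules of type~1. We adjoin further grouplike elements to $U$ when they are needed.

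\paragraph{Cartan twists.} Let $s$ be a skew-symmetric form on $P$, and $\chi(\lambda,\mu):=q^{(\lambda,\mu)+s(\lambda,\mu)}$. For a $U$-module algebra $A$, let $A^s$ be $A$ with the product $q^{s(\wt a,\wt b)/2}ab$. Multiply the operators $E_\alpha$ and $F_\alpha$ by $q^{s(\alpha,\mu)/2}$ on the weight space $\mu$, and keep their names. Let $K_\alpha^+$ and $K_\alpha^-$ act on this space by $\chi(\alpha,\mu)$ and $\chi(\mu,\alpha)^{-1}$. With $\hat q:=q-q^{-1}$ we have $[E_\alpha,F_\beta]=\delta_{\alpha\beta}(K_\alpha^+-K_\alpha^-)/\hat q$, and $A^s$ is a module algebra for the coproduct
\[
\Delta E_\alpha=E_\alpha\otimes1+K_\alpha^+\otimes E_\alpha,\qquad\Delta F_\alpha=F_\alpha\otimes K_\alpha^-+1\otimes F_\alpha .
\]
The $E_\alpha$ generate an algebra $U^+$ with defining relations $\ad(E_\alpha)^{1-(\alpha,\beta)}E_\beta=0$, $\alpha\neq\beta$. The $F_\alpha$ generate $U^-$. We also use the coproduct $\bar\Delta E_\alpha=E_\alpha\otimes1+K_\alpha^-\otimes E_\alpha$.

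Let $\Theta=\sum_\eta\Theta_\eta$, $\Theta_\eta\in U^-_{-\eta}\otimes U^+_\eta$, be the inverse of Lusztig's quasi-$R$-matrix, conjugated by the Cartan twist. Put $\Theta_{13}^\pm:=\sum_\eta(\Theta_\eta)_{13}(1\otimes K_\eta^\pm\otimes1)$. The standard identities \cite[Ch.~4]{lusztig} become
\begin{equation}\label{eq:theta}
\begin{gathered}
(\Delta\otimes1)\Theta=\Theta_{13}^-\Theta_{23},\qquad(1\otimes\Delta)\Theta=\Theta_{13}^+\Theta_{12},\qquad(1\otimes\bar\Delta)\Theta=\Theta_{12}\Theta_{13}^-,\\
\Theta\,\Delta(E_\alpha)=\bar\Delta(E_\alpha)\,\Theta,\qquad\Theta_{23}\Theta_{13}^+\Theta_{12}=\Theta_{12}\Theta_{13}^-\Theta_{23}.
\end{gathered}
\end{equation}
Moreover, $\sum_l\Theta_{l\alpha}=\ee(F_\alpha\otimes E_\alpha)$, where $\ee(t):=\sum_l\hat q^{\,l}t^l/(l)!$ and $(l):=1+q^{-2}+\dots+q^{-2(l-1)}$. If $t_1t_2=q^2t_2t_1$, then $\ee(t_1)\ee(t_2)=\ee(t_1+t_2)$.

\paragraph{The twist of a triple.} A Cartan part for a BD triple $\bg$ of $\mathfrak g$ is a form $s$ such that
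\begin{equation}\label{eq:bd}
K^+_{\gamma\alpha}=K^-_\alpha,\qquad\alpha\in\Gamma_1 .
\end{equation}
This is the usual equation $(\gamma\alpha\otimes1+1\otimes\alpha)r_0=0$. It implies that $\gamma$ preserves $\chi$ on $\Gamma_1$. So there are algebra endomorphisms $\gamma$ of $U^+$ and $\gamma^*$ of $U^-$ with $\gamma E_\alpha=E_{\gamma\alpha}$ and $\gamma^*F_{\gamma\alpha}=F_\alpha$, which kill the other generators. They are adjoint for the pairing whose canonical element is $\Theta$, that is, $(1\otimes\gamma)\Theta=(\gamma^*\otimes1)\Theta$. With $\tau:=\gamma^*\otimes1$, define the finite product
\[
J:=\tau(\Theta)\,\tau^2(\Theta)\,\tau^3(\Theta)\cdots=\sum J^-\otimes J^+ .
\]
This is the twist of Etingof, Schedler and Schiffmann~\cite{ess}. We check it in our conventions by their fixed point argument.

\begin{lemma}\label{l:cocycle}
$(\Delta\otimes1)(J)\,J_{12}=(1\otimes\Delta)(J)\,J_{23}$.
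\end{lemma}
\begin{proof}
On the completion of $U^-\otimes U\otimes U^+$ by the degrees of the outer factors, put $\pi_1(W):=\gamma_1^*(\Theta_{13}^+\Theta_{12}W)$ and $\pi_3(W):=\gamma_3(\Theta_{13}^-\Theta_{23}W)$. By~\eqref{eq:bd}, $\gamma_1^*(\Theta_{13}^+)=\gamma_3(\Theta_{13}^-)$. So the last identity in~\eqref{eq:theta} shows that $\pi_1$ and $\pi_3$ commute. As $\gamma$ is nilpotent, a fixed point of $\pi_i$ is determined by its image under the counit $\epsilon_i$ of the $i$th factor. The left-hand side $W$ is fixed by $\pi_3$. So is $\pi_1W$, and $\epsilon_3$ sends both to $J$. Hence $\pi_1W=W$. The right-hand side is also fixed by $\pi_1$, and $\epsilon_1$ sends both sides to $J$.
\end{proof}

The \emph{twisted algebra} $A^\bg$ is $A^s$ with the product $a*b:=\sum(J^-a)(J^+b)$. The twist replaces the standard classical $r$-matrix by the BD $r$-matrix
\[
r_0+\sum_{\eta>0}f_\eta\otimes e_\eta+\sum_{l\geq1}\sum_{\eta>0}f_\eta\wedge\gamma^le_\eta .
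\]
The vectors $\gamma\alpha-\alpha$ are linearly independent, and the weight of every term of $J-1$ is a nonzero sum of such vectors. In particular, if $A$ is a domain, so is $A^\bg$: lowest weight components multiply as in $A^s$.

\subsection{Moduli algebras}\label{s:moduli}
\paragraph{Fusion.} Let $A$ be a module algebra for $\mathfrak g=\sll_n\oplus\sll_n\oplus\mathfrak g'$. Its \emph{fusion} has the product $\sum(R'a)(R''b)$, where $R=\sum R'\otimes R''$ is the standard universal $R$-matrix, $R'$ acts through the second copy of $\sll_n$, and $R''$ through the first. It is a module algebra for $\sll_n\oplus\mathfrak g'$, with $\sll_n$ acting diagonally.

Fusion is a BD twist. Let $\gamma$ send each root $\alpha^{(2)}$ of the second copy to the same root $\alpha^{(1)}$ of the first, and let
\begin{equation}\label{eq:fus}
s(\lambda,\mu):=(\lambda_2,\mu_1)-(\lambda_1,\mu_2).
\end{equation}
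Comparing the powers of $q$ in the terms $\Theta_\eta$, one finds that multiplication by $q^{(\lambda_1,\lambda_2)/2}$ on each weight space $\lambda$ is an isomorphism from $A^\bg$ to the fusion. On $A^\bg$ the diagonal action is given, in the rescaled generators, by
\begin{equation}\label{eq:diag}
E_\alpha=E_{\alpha^{(1)}}+E_{\alpha^{(2)}},\qquad F_\alpha=F_{\alpha^{(1)}}+F_{\alpha^{(2)}},\qquad K_\alpha=K^+_{\alpha^{(2)}},\qquad K_\alpha^{-1}=K^-_{\alpha^{(1)}}.
\end{equation}

\paragraph{The bigon.} The algebra of quantum matrices has generators $t_{ij}$, with $t_{11}t_{12}=qt_{12}t_{11}$. It carries a row action and a column action, in which $E_i$ changes the index $i+1$ to $i$. Its relations span the submodule $S^2\otimes\Lambda^2\oplus\Lambda^2\otimes S^2$ of the tensor square of the space of generators. To the bigon we attach $\OO_q(\SL_n)$. Here the first copy of $\sll_n$ acts on the rows through the diagram automorphism $i\mapsto n-i$, and the second copy acts on the columns. The generators then span $V^*\otimes V$, where $V$ is the vector representation.

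\paragraph{Surfaces.} To fuse two marked points $v_1,v_2$ of a possibly disconnected surface, attach a triangle to the boundary near them, and replace them by a point $v$ on its third side. We orient the boundary so that this joins the arc arriving at $v_2$ to the arc leaving $v_1$. The arc arriving at $v_1$ now arrives at $v$, and the arc leaving $v_2$ now leaves $v$. A puncture is created exactly when an arc goes from $v_1$ to $v_2$.

A marked surface $S$ retracts onto a graph whose vertices are the marked points. This presents $S$ as an iterated fusion of bigons, one for each edge. The same fusions, applied to a tensor power of $\OO_q(\SL_n)$, give the moduli algebra $\LL(S)$ of~\cite{ags,br}. It has one action of $U_q(\sll_n)$ for each marked point. It is known to depend only on $S$ and to coincide with the stated skein algebra; see~\cite{bbj,ls}. We define $\LL(S,\bg)$ as its twist by the direct sum of the triples $\bg^v$.

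For the punctured monogon one obtains the reflection equation algebra $\LL^\dagger$, which quantizes $\SL_n^\dagger$; see~\cite{majid,dm}. For the punctured bigon, the graph with two parallel edges gives the quantized ring of $D(\SL_n)$. The pair $(\bg^r,\bg^c)$ of~\cite{v} corresponds to the maps $\gamma_c$ and $w_0\gamma_r^{-1}w_0$ at the two marked points, because our row action involves the transposition and the diagram automorphism. So Corollary~\ref{c:main} is a special case of Theorem~\ref{t:main}.

\section{Description of the twisted seed}\label{s:descr}
\subsection{Admissible algebras}
A $U$-module algebra $A$ with a seed $\Sigma$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] $A=\up(\Sigma)$, the action on $\A$ is trivial, the variables of $\Sigma$ are weight vectors, and the grading by weights is maximal.
\item[(A2)] For each $\alpha\in\Pi$, there is exactly one frozen variable $u_\alpha$ with $E_\alpha u_\alpha\neq0$, and exactly one frozen variable $w_\alpha$ with $F_\alpha w_\alpha\neq0$. They satisfy $E_\alpha^2u_\alpha=F_\alpha^2w_\alpha=0$. The $u_\alpha$ are distinct, and the Laurent expansion of $E_\alpha u_\alpha$ has coefficients in $\K$.
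\item[(A3)] $A$ has an algebra filtration by finite-dimensional submodules whose associated graded ring is a domain.
\end{itemize}

We use two known theorems. Quantum matrix algebras~\cite{gy} and $\OO_q(\SL_n)$ \cite[Theorem~B]{qy} are ordinary quantum upper cluster algebras, with frozen variables not inverted, and with seeds that consist of quantum minors. For $\SL_n$ and for $(n-1)\times n$ matrices, the frozen variables are the upper right and lower left corner minors of sizes $1,\dots,n-1$. In both cases the weights have rank $2n-2$, and (A1) and (A2) follow.

For (A3) we filter by the degree in the generators. The graded ring of $\OO_q(\SL_n)$ is $\OO_q(\Mat_n)/(\det_q)$, which embeds into a quantum torus because $\det_q$ is frozen. Therefore (A3) holds for all tensor powers of $\OO_q(\SL_n)$ and for all their twists.

Given a BD triple, draw an arrow $w_\alpha\to u_{\gamma\alpha}$ between frozen variables for each $\alpha\in\Gamma_1$. We call $\bg$ \emph{aperiodic for $A$} if there are no oriented cycles, loops included. Each vertex has at most one incoming arrow, so the graph is then a union of rooted trees.

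\begin{theorem}\label{t:twist}
Let $A$ be admissible and $\bg$ aperiodic for $A$. There are a seed $\Sigma_\bg$ in the torus of $A^s$ and an $\A$-algebra isomorphism $\Phi:A^\bg\to\up(\Sigma_\bg)$, which preserves weights modulo the vectors $\gamma\alpha-\alpha$. The seed $\Sigma_\bg$ keeps all pairs $(b_k,p_k)$ of $\Sigma$. For each $\alpha\in\Gamma_1$ it has a new mutable index, with trivial string and $\wt b_\alpha=\gamma\alpha-\alpha$. Its frozen variables are, up to scalars, the products of the old ones over the trees.
\end{theorem}

The Cartan twist only adds $s(\wt\cdot,\wt\cdot)$ to $\Lambda$, and it does not change the spaces $\T[k]$. Until the end of Section~\ref{s:complete} we therefore write $A$ for $A^s$. Let $\F$ be the localization of $\T$ at its nonzero weight vectors.

\subsection{Operators and the map $\Phi$}
Let $d$ be a product of frozen variables. It commutes with every $y_k$. By (A1) there is a character $\theta_d$ such that $da=\theta_d(\wt a)\,ad$ for all weight vectors $a$.

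\begin{lemma}\label{l:order}
Assume only (A1), and that $E_\alpha$ and $F_\alpha$ act nontrivially. Let $\varepsilon$ and $\varepsilon'$ be the largest integers with $E_\alpha^\varepsilon d\neq0$ and $F_\alpha^{\varepsilon'}d\neq0$. Then
\[
\theta_d(\alpha)\chi(\alpha,\wt d)=q^{-2\varepsilon},\qquad\theta_d(\alpha)\chi(\wt d,\alpha)^{-1}=q^{-2\varepsilon'}.
\]
\end{lemma}
\begin{proof}
Write $E=E_\alpha$, $k(a)=\chi(\alpha,\wt a)$ and $\theta(a)=\theta_d(\wt a)$. Choose a weight vector $a$ with $Ea\neq0=E^2a$. Apply $E^{\varepsilon+1}$ to the relation between $d$ and $a$, and $E^\varepsilon$ to the relation between $d$ and $Ea$. This gives
\begin{align*}
k(d)(E^\varepsilon d)(Ea)&=\theta(a)k(a)^\varepsilon(Ea)(E^\varepsilon d),\\
(E^\varepsilon d)(Ea)&=\theta(a)\theta_d(\alpha)k(a)^\varepsilon q^{2\varepsilon}(Ea)(E^\varepsilon d).
\end{align*}
The first formula follows. The second is the same statement for $F_\alpha$ acting on the opposite algebra.
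\end{proof}

Define elements of $A_\loc$ of weights $\alpha$ and $-\alpha$ by
\[
X_\alpha:=(1-q^{-2})^{-1}(E_\alpha u_\alpha)u_\alpha^{-1},\qquad Y_\alpha:=(1-q^{-2})^{-1}w_\alpha^{-1}(F_\alpha w_\alpha).
\]
They play the role of the potentials of Goncharov and Shen~\cite{gs}.

\begin{lemma}\label{l:inner}
For $f\in A$,
\begin{equation}\label{eq:inner}
E_\alpha f=X_\alpha f-K_\alpha^+(f)X_\alpha,\qquad F_\alpha f=fY_\alpha-Y_\alpha K_\alpha^-(f).
\end{equation}
There is an algebra homomorphism $\mu:U^+\to A_\loc$ with $\mu(E_\alpha)=X_\alpha$.
\end{lemma}
\begin{proof}
Keep the notation of the previous proof, with $d=u=u_\alpha$. Applying $E$ to $uf=\theta(f)fu$ and using Lemma~\ref{l:order}, we get
\[
(Eu)f-\theta(f)k(f)f(Eu)=\theta(f)(1-q^{-2})(Ef)u.
\]
Right multiplication by $u^{-1}$ gives the first formula. The second follows in the opposite algebra. We use~\eqref{eq:inner} to extend the skew derivations $E_\alpha$ and $F_\alpha$ to $\F$.

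For $\beta\neq\alpha$ we have $E_\alpha u_\beta=0$. Hence $E_\alpha^l(X_\beta)$ is proportional to $\bigl((\ad(E_\alpha)^lE_\beta)u_\beta\bigr)u_\beta^{-1}$, which vanishes for $l=1-(\alpha,\beta)$. By~\eqref{eq:inner}, this is the Serre relation for $X_\alpha$ and $X_\beta$.
\end{proof}

Now set
\[
\Phi(a):=\sum(J^-a)\,\mu(J^+),\qquad a\in A.
\]
The sum is finite. This is a quantum counterpart of the rational Poisson maps of~\cite{unified,gv} and of the birational quasi-isomorphisms of~\cite{v}.

\begin{proposition}\label{p:phi}
The map $\Phi:A^\bg\to A[u_\beta^{-1}\mid\beta\in\Gamma_2]$ is an injective algebra homomorphism.
\end{proposition}
\begin{proof}
By~\eqref{eq:inner}, $\mu(z)f=\sum(z_{(1)}f)\mu(z_{(2)})$ for $z\in U^+$. Apply the map $z\otimes z'\otimes z''\mapsto(za)(z'b)\mu(z'')$ to the identity of Lemma~\ref{l:cocycle}. The left-hand side gives $\Phi(a*b)$, and the right-hand side gives $\Phi(a)\Phi(b)$. If the weights are ordered so that all $\gamma\alpha-\alpha$ are positive, then $a$ and $\Phi(a)$ have the same lowest component. So $\Phi$ is injective.
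\end{proof}

\subsection{The new mutable directions}\label{s:new}
Fix $\alpha\in\Gamma_1$, put $\beta:=\gamma\alpha$, and abbreviate
\[
u:=u_\beta,\quad w:=w_\alpha,\quad E:=E_\beta,\quad F:=F_\alpha,\quad X:=X_\beta,\quad Y:=Y_\alpha,\quad K:=K_\beta^+=K_\alpha^-.
\]
We have $\alpha\neq\beta$, and $u\neq w$ by aperiodicity. Hence $F(X)=E(Y)=0$. Since $K(X)=q^2X$ and $K(Y)=q^2Y$, this gives $XY=q^2YX$. Consider the commuting automorphisms of $\F$
\[
\sigma(f):=XK^{-1}(f)X^{-1},\qquad\sigma'(f):=Y^{-1}K^{-1}(f)Y.
\]
They satisfy
\begin{equation}\label{eq:sigma}
Ef=\bigl((\sigma-1)Kf\bigr)X,\qquad Ff=Y\bigl((\sigma'-1)Kf\bigr).
\end{equation}
Let $\F_{i,j}$ be their joint eigenspace with eigenvalues $(q^{2i},q^{2j})$, and let $\B:=\bigoplus_{i,j\in\mathbb Z}\F_{i,j}$. Symbols such as $\F_{\geq0,*}$ denote the evident partial sums. We have $X\in\F_{-1,0}$ and $Y\in\F_{0,-1}$. Since $E^2u=F^2w=0$, we have $u\in\F_{1,0}$ and $w\in\F_{0,1}$. The other frozen variables and $\A$ lie in $\F_{0,0}$. Finally, put
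\[
z_0:=\hat q^{-1}(1-q^{-2})^{-1},\qquad Z:=z_0Y^{-1}\in\F_{0,1}.
\]
Then $F(Z)=\hat q^{-1}$ and $ZX=q^2XZ$.

\begin{lemma}\label{l:bigrade}
\begin{enumerate}[(i)]
\item $A\subset\F_{\geq0,\geq0}$. For $f\in A_\loc$, the smallest first and second indices among the components of $f$ are $\nu_u(f)$ and $\nu_w(f)$.
\item For $\zeta\in\Pi$ we have $X_\zeta-\delta_{\zeta\alpha}Z\in\F_{*,\leq0}$. If $\zeta\neq\beta$, then $X_\zeta\in\F_{\geq0,*}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By~\eqref{eq:sigma}, $E^lf=0$ is equivalent to $\prod_{i=0}^{l-1}(\sigma-q^{2i})f=0$, and similarly for $F$. Both operators are locally nilpotent on $A$, which proves the inclusion. In particular $X\notin A$, so $\nu_u(X)=-1$.

Let $f\in A$ with $\nu_u(f)=0$. By~\eqref{eq:sigma}, $\nu_u((\sigma-1)f)>0$. If $f$ had no component with first index $0$, it would be obtained from $(\sigma-1)f$ by a polynomial in $\sigma$. This is impossible, since $\sigma$ preserves $\nu_u$. Multiplying by frozen Laurent monomials gives the claim for $u$. The proof for $w$ is the same.

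(ii) The second claim follows from (i), since $u_\zeta\neq u$. The Leibniz rule and~\eqref{eq:inner} give
\[
[F,E_\zeta]f=F(X_\zeta)K(f)-K_\zeta^+(f)F(X_\zeta).
\]
Comparing with the relations of $U$, we see that $g:=F(X_\zeta-\delta_{\zeta\alpha}Z)$ satisfies $gK(f)=K_\zeta^+(f)g$ for $f\in A$, hence for all $f\in\F$. For $f=Y$ this reads $Y^{-1}gY=q^{-2}\chi(\zeta,\alpha)^{-1}g$. As $g$ has weight $\zeta-\alpha$, we also have $K^{-1}(g)=q^{-2}\chi(\zeta,\alpha)g$. Thus $\sigma'(g)=q^{-4}g$. The operator $F$ maps $\F_{*,j}$ to $\F_{*,j-1}$, injectively if $j\neq0$. Therefore $X_\zeta-\delta_{\zeta\alpha}Z\in\F_{*,0}\oplus\F_{*,-1}$.
\end{proof}

Grade $\B$ by $i-j$, and let $\nu_\alpha$ be the lowest degree valuation on $\F$. Conjugation by $y:=XY$ equals $\sigma\sigma'^{-1}$, so it acts on $\B_l$ by $q^{2l}$. Put
\[
\xi:=Z+X=(z_0+y)Y^{-1},
\]
and let $\OO_\alpha\subset\F$ be the ring generated by $\xi$ and all $f$ with $\nu_\alpha(f)\geq0$. By Lemma~\ref{l:local},
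\begin{equation}\label{eq:BO}
\B\cap\OO_\alpha=\B_{\geq0}\oplus\bigoplus_{l>0}\B_0\,\xi^l.
\end{equation}

\begin{proposition}\label{p:newdir}
On $\T$, the valuation $\nu_\alpha$ is the lowest degree with respect to a linear form on $M$, also denoted $\nu_\alpha$. The lowest term of $y$ in $\T$ is $a_\alpha x^{b_\alpha}$, where $a_\alpha\in\K^*$, $\wt b_\alpha=\beta-\alpha$ and $\Lambda(b_\alpha,\cdot)=2\nu_\alpha$. The lowest term of $Y$ is a unit of $\T$.
\end{proposition}
\begin{proof}
Each space $\{f\in\T\mid\nu_\alpha(f)\geq l\}$ is graded by weights and stable under conjugation by monomials. By~\eqref{eq:rigid}, it is the sum of its intersections with the spaces $\A x^m$. As $\nu_\alpha$ vanishes on $\A\setminus0$, the first claim follows.

Write $\ini(f)$ for the lowest term of $f\in\T$. Each variable $x_i$ lies in $\B$, so $\ini(y)x_i=q^{2\nu_\alpha(x_i)}x_i\ini(y)$. Every exponent $b$ occurring in $\ini(y)$ therefore satisfies $\Lambda(b,\cdot)=2\nu_\alpha$, and it has weight $\beta-\alpha$. By~\eqref{eq:rigid} there is only one. Hence $\ini(X)$ and $\ini(Y)$ are single terms as well. The coefficient of $\ini(X)$ lies in $\K$ by (A2). By Lemma~\ref{l:bigrade}(ii), $\nu_\alpha(X_\alpha-Z)\geq0$, so $\ini(X_\alpha)\ini(Y)=z_0$. Thus $\ini(Y)$ is a unit, and $a_\alpha\in\K^*$.
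\end{proof}

\paragraph{The seed $\Sigma_\bg$.} Multiplying the monomials $x^m$ by a character of their weights changes neither the $y_k$ nor $\up(\Sigma)$. The weights $\gamma\alpha-\alpha$ are linearly independent and $\K$ is algebraically closed, so we may arrange that $a_\alpha=qz_0$ for all $\alpha\in\Gamma_1$. Then $\xi$ differs from $z_0(1+qx^{b_\alpha})\ini(Y)^{-1}$ by an element with $\nu_\alpha\geq0$. By Lemma~\ref{l:local}, $\T\cap\OO_\alpha$ is the ring $\T[\alpha]$ attached to $b_\alpha$ and the trivial string.

Modulo the old mutable $\nu_k$, the form $\nu_\alpha$ equals $\nu_{u_{\gamma\alpha}}-\nu_{w_\alpha}$. Therefore the old mutable $\nu_k$, the $\nu_\alpha$, and the $\nu_d$ for the roots $d$ of the trees form a basis of $M^*$. The dual basis, with the vectors $b_k$ and $b_\alpha$, is the seed $\Sigma_\bg$. The variable dual to $\nu_d$ is the product over the tree rooted at $d$. By Proposition~\ref{p:bound},
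\begin{equation}\label{eq:newbound}
\up(\Sigma_\bg)=\{f\in A_\loc\mid f\in\OO_\alpha\text{ for all }\alpha\in\Gamma_1,\ \ \nu_d(f)\geq0\text{ for all roots }d\text{ of the trees}\}.
\end{equation}

\section{Completeness and regularity}\label{s:complete}
In this section we finish the proof of Theorem~\ref{t:twist} by showing that $\Phi(A)=\up(\Sigma_\bg)$.

\subsection{Completeness}
\begin{lemma}\label{l:conv}
Let $\mu_1,\mu_2:U^+\to\F$ be weight preserving algebra homomorphisms, and $\Omega_i:=(1\otimes\mu_i)\Theta$. Let $W\subset\F$ be a subspace containing $1$.
\begin{enumerate}[(i)]
\item If $W$ is stable under all maps $f\mapsto\mu_1(E_\zeta)f-K_\zeta^-(f)\mu_2(E_\zeta)$, then $\Omega_1\Omega_2^{-1}\in U^-\hat\otimes W$.
\item If $W$ is stable under all maps $f\mapsto\mu_1(E_\zeta)f-K_\zeta^+(f)\mu_2(E_\zeta)$, then $\Omega_1^{-1}\Omega_2\in U^-\hat\otimes W$.
\end{enumerate}
\end{lemma}
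\begin{proof}
(i) Adjoin the $K_\zeta^-$ to $U^+$ and to $\F$ as smash products. With the coproduct $\bar\Delta$ and its antipode $\bar S$, the formula $z\bullet f:=\sum\mu_1(z_{(1)})f\mu_2(\bar Sz_{(2)})$ defines an action in which $E_\zeta$ acts by the given map. Apply $z\mapsto z\bullet1$ to the second factor of $\Theta$. The result lies in $U^-\hat\otimes W$. Since $(1\otimes\bar\Delta)\Theta=\Theta_{12}\Theta_{13}^-$, it has the form $\Omega_1C$, where $C$ depends only on $\mu_2$. For $\mu_1=\mu_2$ the result is $1$, so $C=\Omega_2^{-1}$.

(ii) Argue in the same way with $\Delta$ and $(1\otimes\Delta)\Theta^{-1}=\Theta_{12}^{-1}(\Theta_{13}^+)^{-1}$.
\end{proof}

\begin{proposition}\label{p:complete}
$\Phi(A)\subseteq\up(\Sigma_\bg)$.
\end{proposition}
\begin{proof}
The conditions $\nu_d\geq0$ in~\eqref{eq:newbound} hold by Proposition~\ref{p:phi}. We fix $\alpha$, use the notation of Section~\ref{s:new}, and show that $\Phi(A)\subset\OO_\alpha$.

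\emph{Step 1: one root.} Let $\Phi_\alpha(f):=\sum_l\hat q^{\,l}(F^lf)X^l/(l)!$ for $f\in\F_{\geq0,\geq0}$. An element of $\F_{i,j}$ has the form $gZ^j$ with $g\in\F_{i,0}$, and $F(gZ^j)=\hat q^{-1}(j)\,gZ^{j-1}$. The $q$-binomial formula gives $\Phi_\alpha(gZ^j)=g(Z+X)^j$. By Lemma~\ref{l:bigrade}(i), $\Phi_\alpha(A)\subset\OO_\alpha$.

\emph{Step 2: the other roots.} Put $\Omega:=(1\otimes\mu)\Theta$, $\Omega_\beta:=\ee(F_\beta\otimes X)$ and
\[
\Omega^\circ:=\Omega_\beta^{-1}\,\Omega\;\ee(F_\alpha\otimes Z)^{-1}.
\]
The space $\F_{\geq0,*}$ is stable under $E$ and under right multiplication by $X_\zeta$, $\zeta\neq\beta$. Lemma~\ref{l:conv}(ii), with $\mu_1(E_\zeta)=\delta_{\zeta\beta}X$ and $\mu_2=\mu$, gives $\Omega_\beta^{-1}\Omega\in U^-\hat\otimes\F_{\geq0,*}$. Next,
\[
X_\zeta f-\delta_{\zeta\alpha}K(f)Z=(X_\zeta-\delta_{\zeta\alpha}Z)f+\delta_{\zeta\alpha}z_0Y^{-1}F(f)Y^{-1}.
\]
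This map preserves $\F_{*,\leq0}$, by Lemma~\ref{l:bigrade}(ii) and because $F$ kills $\F_{*,0}$. Lemma~\ref{l:conv}(i), with $\mu_1=\mu$ and $\mu_2(E_\zeta)=\delta_{\zeta\alpha}Z$, gives $\Omega\,\ee(F_\alpha\otimes Z)^{-1}\in U^-\hat\otimes\F_{*,\leq0}$. Since $X\in\F_{*,0}$ and $Z\in\F_{0,*}$, we conclude that $\Omega^\circ\in U^-\hat\otimes\F_{\geq0,\leq0}$. Therefore
\[
\Xi:=\Omega_\beta^{-1}\,\Omega\,\tau(\Omega_\beta)=\Omega^\circ\,\ee(F_\alpha\otimes Z)\,\ee(F_\alpha\otimes X)=\Omega^\circ\,\ee(F_\alpha\otimes\xi)
\]
lies in $U^-\hat\otimes\OO_\alpha$.

\emph{Step 3.} Substitute $\Omega=\Omega_\beta\,\Xi\,\tau(\Omega_\beta)^{-1}$ into the definition of $J$. The product telescopes:
\[
(1\otimes\mu)J=\ee(F_\alpha\otimes X)\,G,\qquad G:=\tau(\Xi)\tau^2(\Xi)\cdots=\sum G'\otimes G''\in U^-\hat\otimes\OO_\alpha .
\]
Thus $\Phi(a)=\sum\Phi_\alpha(G'a)\,G''\in\OO_\alpha$.
\end{proof}

\subsection{Regularity}
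\begin{lemma}\label{l:lowest}
In the notation of Section~\ref{s:new}, let $f\in A_\loc\cap\OO_\alpha$ and $\nu_w(f)\geq0$. Let $\ell$ be a linear form on $P$ with $\ell(\beta-\alpha)>0$. Then the $\ell$-lowest part of $f$ has $\nu_u\geq0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:bigrade}(i), $f\in\F_{*,\geq0}$. So its components in $\B_l$, $l\geq0$, lie in $\F_{\geq0,\geq0}$. By~\eqref{eq:BO}, its component in $\B_{-l}$, $l>0$, is $g(Z+X)^l$ with $g\in\bigoplus_j\F_{j,j}$. The term of $(Z+X)^l$ with the smallest second index is $X^l\in\F_{-l,0}$, so only $j\geq0$ occur in $g$. The weights of $Z$ and $X$ are $\alpha$ and $\beta$. Hence the $\ell$-lowest part of this component is $g'Z^l\in\F_{\geq0,\geq0}$, where $g'$ is the $\ell$-lowest part of $g$. It remains to apply Lemma~\ref{l:bigrade}(i) again.
\end{proof}

\begin{proposition}
$\up(\Sigma_\bg)\subseteq\Phi(A)$.
\end{proposition}
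\begin{proof}
Enumerate $\Gamma_1=\{\alpha_1,\alpha_2,\dots\}$ so that each $w_{\alpha_j}$ is either the root of a tree or equals $u_{\gamma\alpha_i}$ with $i<j$. Choose linear forms with $\ell_i(\gamma\alpha_j-\alpha_j)=\delta_{ij}$, complete them to a basis of $P_{\mathbb Q}^*$, and order the weights lexicographically.

Let $0\neq f\in\up(\Sigma_\bg)$. Take its $\ell_1$-lowest part, then the $\ell_2$-lowest part of the result, and so on. The ring $\OO_{\alpha_j}$ is graded by $\ell_i$ for $i\neq j$, so Lemma~\ref{l:lowest} applies at every step. At the end all frozen valuations are nonnegative. Thus the lowest weight component $f_0$ of $f$ lies in $A$.

The filtration degree of (A3) extends additively to $A_\loc$. Let $N=\deg f$, so that $\deg f_0\leq N$. Since $\deg X_\zeta\leq0$, we also have $\deg\Phi(f_0)\leq N$. By Proposition~\ref{p:complete}, $f-\Phi(f_0)$ lies in $\up(\Sigma_\bg)$. It has degree at most $N$, and its lowest weight is strictly larger. Only finitely many weights occur in $A$ in degrees at most $N$, so the process ends at zero.
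\end{proof}

\section{Case of $U_q(\sll_n)$}\label{s:uq}
Let $\M$ be the fusion of the row and column actions on $\OO_q(\Mat_n)$. It is the twist by the triple that sends the column root $j$ to the row root $n-j$. The quantum $r\times r$ minors span $\Lambda^rV^*\otimes\Lambda^rV$, which contains an invariant $c_r$, unique up to a scalar. These quantum traces are central in $\M$; see~\cite{majid}. We take $c_0=1$ and $c_n=\det_q$, so that $\LL^\dagger=\M/(c_n-1)$. In this section, \emph{homogeneous} refers to the degree together with the diagonal $\sll_n$-weight.

\subsection{The classical limit}
The monomials in the $t_{ij}$ span a lattice in $\M$ over the valuation ring of $\K$. The twist preserves its tensor square and reduces to the identity at $\hbar=0$. So the lattice is a subring, with reduction $\mathbb C[t_{ij}]$. Every nonzero element can be rescaled so that it lies in the lattice and has nonzero reduction, which we denote by a bar. We repeatedly use the following fact.
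\begin{itemize}
\item[(S)] If a homogeneous map of graded lattices, of finite rank in each degree, has injective reduction, then it is injective and its cokernel is free.
\end{itemize}
The polynomials $\bar c_r$ are affine functions of the last row. Put $\kappa:=\det(\partial\bar c_r/\partial t_{nj})_{r,j=1}^n$, a polynomial in the first $n-1$ rows.

\begin{lemma}\label{l:krylov}
The polynomial $\kappa$ is irreducible of degree $\binom n2$. At a generic zero of $\kappa$, the functions $1,\bar c_1,\dots,\bar c_n$ of the last row satisfy exactly one linear relation, and all its coefficients are nonzero.
\end{lemma}
\begin{proof}
Let $L$ be the matrix $(t_{ij})$ with the rows reversed and multiplied by alternating signs. Up to scalars, the $\bar c_r$ are the coefficients of $\det(L+\lambda)$. Replacing them by the traces of powers of $L$, we find that $\kappa$ is proportional to $\det[e,Le,\dots,L^{n-1}e]$, where $e$ is the first basis vector. It vanishes exactly when the last $n-1$ rows of $L+\lambda$ are dependent for some $\lambda$. This locus is irreducible, and $\lambda\neq0$ at its generic point. On upper Hessenberg matrices the determinant equals $\prod_iL_{i+1,i}^{n-i}$, so it is not a proper power. Thus $\kappa$ is irreducible, and the Jacobian matrix has corank one at a generic zero. The relation is $\det(L+\lambda)=0$.
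\end{proof}

\subsection{Deleting a row}
Let $\PP\subset\M$ be the span of the monomials in the first $n-1$ rows. It is a subalgebra, namely the twist of quantum $(n-1)\times n$ matrices by the restriction of our triple to the column roots $2,\dots,n-1$. Let $N_k$ and $D_k$ be the lower left and upper right $k\times k$ minors of the rectangular matrix. The graph on the frozen variables has the arrows
\[
N_{n-1}\to N_{n-2}\to\dots\to N_1,
\]
so the restricted triple is aperiodic.

By Theorem~\ref{t:twist}, $\PP$ is an ordinary quantum upper cluster algebra, and we let $\T$ be its initial torus. Its frozen variables are $D_1,\dots,D_{n-1}$, which are fixed by $\Phi$, and
\[
\varphi:=\Phi^{-1}(N_1\cdots N_{n-1}),\qquad\deg\varphi=\tbinom n2.
\]
The grading by degree and diagonal weight has rank $n$, so it is maximal. The element $D_1=t_{1n}$ has degree one and weight zero, and
\begin{equation}\label{eq:phiD}
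\varphi D_1=q^2D_1\varphi .
\end{equation}
Indeed, before twisting, $t_{1n}$ commutes with $N_k$ for $k<n-1$, and $N_{n-1}t_{1n}=qt_{1n}N_{n-1}$. The other factor $q$ comes from~\eqref{eq:fus}, which gives $s(\wt N_k,\wt t_{1n})=\delta_{k,n-1}$.

\subsection{The generalized exchange relation}
By (S) and Lemma~\ref{l:krylov}, $\PP[c]:=\PP[c_1,\dots,c_n]$ is a polynomial ring over $\PP$. We regard $\T[c]:=\T[c_1,\dots,c_n]$ as a subring of the skew field of $\M$. Let $\M^1$ be the span of the monomials of degree at most one in the last row. It is a $\PP$-bimodule. By (S) it is free on each side, with basis $1,t_{n1},\dots,t_{nn}$. Put
\[
\N:=\bigoplus_{r=0}^n\PP c_r\subset\M^1,\qquad Q:=\M^1/\N.
\]
By (S), $Q$ has a lattice whose reduction $\bar Q$ is the cokernel of the Jacobian matrix.

\begin{lemma}\label{l:pole}
The reduction $\bar\varphi$ is proportional to $\kappa$. Moreover, $\varphi Q=0$, and $Q$ has rank one over the domain $\PP/\varphi\PP$.
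\end{lemma}
\begin{proof}
The modules $\N$ and $\M^1$ have the same rank, so some nonzero $a\in\PP$ satisfies $at_{nj}\in\N$ for all $j$. Then $aQ=0$. Hence the left annihilator of $Q$ is a nonzero graded two-sided ideal.

Fix any seed of $\PP$, and choose a nonzero homogeneous element $a$ of this ideal with the fewest monomials. The ideal contains every $x_ia-q^lax_i$. By minimality, all monomials of $a$ have the same commutation relations with the $x_i$. By~\eqref{eq:rigid}, $a$ is a single monomial. So the coefficients of $t_{nj}$ with respect to $c_0,\dots,c_n$ are Laurent polynomials in every seed. They therefore lie in $\PP_\loc$, and a monomial in $\varphi$ and the $D_k$ annihilates $Q$.

The minors $\bar D_k$ are prime to $\kappa$, so they act injectively on $\bar Q$. By (S), the $D_k$ act injectively on $Q$. Thus $\varphi^lQ=0$ for some $l$. Then $\bar\varphi$ vanishes on the support of $\bar Q$, so $\kappa$ divides $\bar\varphi$. The two have the same degree.

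Let $Q^l$ be the kernel of $\varphi^l$ on $Q$. Multiplication by $\varphi^l$ embeds $Q^l/Q^{l-1}$ into $\N/\varphi\N$, so each nonzero layer has positive rank over $\PP/\varphi\PP$. The ratio of the Hilbert series of $Q$ and $\PP/\varphi\PP$ is
\[
\frac{\sum_{r=1}^n(t-t^r)}{1-t^{n(n-1)/2}}\longrightarrow1\qquad\text{as }t\to1^-.
\]
So the ranks of the layers add up to at most one. There is thus a single layer, of rank one.
\end{proof}

Let $\T_l\subset\T$ be the part of degree $l$ in $\varphi$. By Lemma~\ref{l:pole}, elements of $\M^1$ have at most simple poles along $\varphi$. Let $\rho:\M^1\to\bigoplus_r\T_{-1}c_r$ be the map that takes the polar part.

\begin{proposition}\label{p:exchange}
The image of $\rho$ contains an element
\[
\psi=\sum_{r=0}^nk_rc_r\,x^{m+rb},\qquad k_r\in\K^*,\quad k_0=1,
\]
where $b$ has degree $-1$ and weight zero, and $\Lambda(b,\cdot)=2\nu_\varphi$. The whole image lies in $\T_0\psi$.
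\end{proposition}
\begin{proof}
The image is graded, and stable under left and right multiplication by the variables $x_i\neq\varphi$. Let $\psi$ be a nonzero homogeneous element of it with the fewest terms. As before, all its monomials have the same commutation relations with these variables. By~\eqref{eq:rigid}, $\psi=\sum_rk_rc_rx^{m_r}$ with $k_r\in\K$.

Suppose that $k_l=0$ for some $l$. Since $Q$ has rank one, the coefficient of $c_l$ vanishes on the whole image. Write $\varphi t_{nj}=\sum_ra_{jr}c_r$, with $\varphi$ scaled so that $\bar\varphi=\kappa$. Then $a_{jl}\in\varphi\PP$ for all $j$. By (S), the $a_{jr}$ lie in the lattice, and $\kappa$ divides the reduction of $a_{jl}$. The reductions satisfy $\kappa t_{nj}=\sum_r\bar a_{jr}\bar c_r$, so $(\bar a_{jr})_{r\geq1}$ is the adjugate of the Jacobian matrix. At a generic zero of $\kappa$ it has a nonzero row. This row gives a relation among $1,\bar c_1,\dots,\bar c_n$ that omits $\bar c_l$, contrary to Lemma~\ref{l:krylov}.

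So all $k_r$ are nonzero, and we normalize $k_0=1$. Put $m:=m_0$ and $b:=m_1-m_0$. By homogeneity and~\eqref{eq:rigid}, $m_r=m+rb$. The monomial $x^b$ commutes with all variables other than $\varphi$. It has the same degree and weight as $D_1^{-1}$, so~\eqref{eq:phiD} gives $x^b\varphi=q^2\varphi x^b$. Finally, since $Q$ has rank one, each element of the image is $h\psi$ with $h$ in the skew field of $\T_0$. The coefficient of $c_0$ shows that $h\in\T_0$.
\end{proof}

Let $\T[\varphi]\subset\T[c]$ be the ring generated by $\T_{\geq0}[c]$ and $\psi$.

\begin{proposition}\label{p:M}
$\M=\PP[\varphi^{-1}][c]\cap\T[\varphi]$.
\end{proposition}
\begin{proof}
The algebra $\M$ is generated by $\PP$ and the $t_{nj}$, because its reduction is. These generators lie in the intersection by Lemma~\ref{l:pole} and Proposition~\ref{p:exchange}.

Conversely, let $f$ lie in the intersection. Then $\varphi^lf\in\M$ for some $l\geq0$, which we take minimal. Choose $\tilde\psi\in\M^1$ with $\rho(\tilde\psi)=\psi$. By induction on the order of the pole, $f\in\sum_j\T_{\geq0}[c]\tilde\psi^j$. Hence $gf\in\M$ for a monomial $g$ in the variables other than $\varphi$.

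We claim that $g$ acts injectively on $\M/\varphi\M$. By (S), this space and $\PP/\varphi\PP$ have lattices whose reductions are the corresponding polynomial rings modulo $\kappa$. The class of $g$ in $\PP/\varphi\PP$ is nonzero, so after rescaling it has nonzero reduction. Since $\kappa$ is irreducible, the claim follows from (S).

If $l>0$, then $g\varphi^lf$ is proportional to $\varphi^lgf\in\varphi\M$. The claim gives $\varphi^{l-1}f\in\M$, contrary to the choice of $l$.
\end{proof}

\subsection{The final proof}
\begin{proposition}\label{p:monogon}
The algebra $\LL^\dagger$ is admissible for the diagonal action, with $\A=\K[c_1,\dots,c_{n-1}]$ and frozen variables $u_i=w_i=D_{n-i}$. After rescaling the $c_r$, its only nontrivial string is $(1,c_1,\dots,c_{n-1},1)$.
\end{proposition}
\begin{proof}
Adjoin to the rings in Proposition~\ref{p:M} an invertible central element $z$ of degree one with $z^n=k_nc_n$, and take the parts of degree zero. Both operations commute with intersections. The algebra $\M$ becomes $\LL^\dagger$. The ring $\T[c]$ becomes the quantum torus with monomials $x^mz^{-\deg m}$ over the polynomial ring in $k_rc_rz^{-r}$, $0<r<n$. These elements are the rescaled $c_r$. Declare $\varphi$ mutable, with the vector $b$ and the string $(1,c_1,\dots,c_{n-1},1)$. By Proposition~\ref{p:bound}, the intersection becomes the upper cluster algebra of this seed.

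The vector $b$ has weight zero, the weights have rank $n-1$, and $n-1$ frozen variables remain. This gives (A1). The minor $D_k$ is a highest vector for the rows and a lowest vector for the columns. So the diagonal $E_i$ acts on it through the columns, and the diagonal $F_i$ through the rows. Both kill $D_k$ unless $k=n-i$, and their squares kill it. The element $E_iD_{n-i}$ lies in $\PP$, so its expansion does not involve $c_1,\dots,c_{n-1}$. This gives (A2). Condition (A3) holds because $\LL^\dagger$ is a twist of $\OO_q(\SL_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uq}]
We use two standard facts \cite[Ch.~7]{joseph}, \cite{majid}. First, $\LL^\dagger$ is isomorphic, as a module algebra, to the $\ad$-finite part of $U_q(\sll_n)$, which contains the $K_{-2\omega_i}$. Second, $U_q(\sll_n)$ is free over the localization of this subalgebra at the $K_{-2\omega_i}$, with basis $K_\lambda$, $\lambda\in P/2P$.

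By Lemma~\ref{l:order}, $D_{n-i}$ has the same commutation relations as $K_{-2\omega_i}$, and both have weight zero. By~\eqref{eq:rigid}, $K_{-2\omega_i}=aD_{n-i}$ with $a\in\A$. Then $a$ is invertible in $U_q(\sll_n)$. Its inverse is central, hence lies in $\LL^\dagger$, so $a\in\K^*$. Now enlarge $M$ by the halves of the frozen basis vectors, and invert the frozen variables. By Proposition~\ref{p:bound}, this adjoins exactly the elements $K_\lambda$, $\lambda\in P$, to $\LL^\dagger$. The seed has $n(n-1)$ variables, of which $n-1$ are frozen.
\end{proof}

\begin{remark}\label{r:unfold}
To embed $U_q(\sll_n)$ into an ordinary quantum upper cluster algebra, replace $e_\varphi$ by a sum $f_1+\dots+f_n$ of mutable basis vectors. Add frozen basis vectors $l_1,\dots,l_{n-1}$, and put $l_n:=-\sum_{i<n}l_i$. Set $\Lambda(f_j,e_i):=\Lambda(e_\varphi,e_i)/n$ and $\Lambda(l_i,f_j):=2\delta_{ij}-2/n$, the other new pairings being zero. With the vectors $b+l_j$ and trivial strings at the $f_j$, this is a seed in the sense of~\cite{bz}, after a root of $q$ is taken. Send the string polynomial $\sum_rc_rt^r$ to $\prod_j(1+x^{l_j}t)$. Proposition~\ref{p:bound} shows that this embeds $U_q(\sll_n)$ into the new upper cluster algebra, with frozen variables inverted.
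\end{remark}

\section{Case of an arbitrary surface}\label{s:surf}
\begin{proposition}\label{p:fusion}
Let $A$ be admissible for $\sll_n\oplus\sll_n\oplus\mathfrak g'$, and let the fusion triple be aperiodic for $A$. Then the fusion is admissible for $\sll_n\oplus\mathfrak g'$. For a root $\alpha$ of the diagonal copy, the new $u_\alpha$ and $w_\alpha$ are the products over the trees that contain $u_{\alpha^{(2)}}$ and $w_{\alpha^{(1)}}$. For a root of $\mathfrak g'$, they are the products over the trees that contain the old $u_\alpha$ and $w_\alpha$.
\end{proposition}
\begin{proof}
The vectors $\alpha^{(1)}-\alpha^{(2)}$ span the kernel of the restriction of weights. So Theorem~\ref{t:twist} gives (A1), and (A3) is inherited.

Let $\alpha$ be a root of the diagonal copy. Since $K_\alpha$ acts nontrivially, so do $E_\alpha$ and $F_\alpha$. Let $d$ be a new frozen variable. We apply Lemma~\ref{l:order} to $d$ in the fusion, and to the factors of $\Phi(d)$ in $A^s$. The left-hand sides in that lemma are multiplicative. By~\eqref{eq:diag}, the number $\varepsilon$ for $(d,\alpha)$ is therefore the multiplicity of $u_{\alpha^{(2)}}$ in $\Phi(d)$, and $\varepsilon'$ is the multiplicity of $w_{\alpha^{(1)}}$. The same argument applies to the roots of $\mathfrak g'$. The old variables $u_\zeta$ with $\zeta\notin\Gamma_2$ are the roots of distinct trees, so the new $u_\alpha$ are distinct.

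It remains to check the condition on coefficients. Abbreviate $E^{(i)}:=E_{\alpha^{(i)}}$ and $X^{(i)}:=X_{\alpha^{(i)}}$. The operator $E^{(1)}$ commutes with $J^-$, and $E^{(2)}$ kills $\mu(J^+)$. Hence~\eqref{eq:inner} and~\eqref{eq:bd} give
\begin{align*}
X^{(1)}\Phi(a)&=\Phi(E^{(1)}a)+\sum(K^-_{\alpha^{(2)}}J^-a)\,X^{(1)}\mu(J^+),\\
X^{(2)}\Phi(a)&=\sum(E^{(2)}J^-a)\,\mu(J^+)+\Phi(K_\alpha a)X^{(2)}.
\end{align*}
By the identity $\bar\Delta(E_\alpha)\Theta=\Theta\Delta(E_\alpha)$, the two sums add up to $\Phi(E^{(2)}a)+\Phi(K_\alpha a)X^{(1)}$. Thus
\[
\Phi(E_\alpha a)=(X^{(1)}+X^{(2)})\Phi(a)-\Phi(K_\alpha a)(X^{(1)}+X^{(2)}).
\]
For a frozen variable $a$, the right-hand side has coefficients in $\K$. For a root $\zeta$ of $\mathfrak g'$, the map $\Phi$ commutes with $E_\zeta$, and~\eqref{eq:inner} gives the same conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
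Choose a graph for $S$ in which each puncture is bounded by a single loop, and fuse the two ends of each such loop first. Then $S$ is obtained from $p$ punctured monogons and some bigons by fusions that create no puncture.

We claim that at every stage the algebra is admissible, that its frozen variables $d_{a,i}$ are indexed by the boundary arcs $a$ and by $1\leq i\leq n-1$, and that
\begin{equation}\label{eq:arcs}
u_i^v=d_{a,i}=w_i^{v'}\qquad\text{if the arc }a\text{ goes from }v\text{ to }v'.
\end{equation}
For the bigon this is the action on the corner minors, and for the punctured monogon it is Proposition~\ref{p:monogon}. The claim thus holds for the initial tensor product, which satisfies (A3) as a twist of a tensor power of $\OO_q(\SL_n)$.

When $v_1$ is fused with $v_2$, the arrows are $d_{a,i}\to d_{a',i}$, where $a$ arrives at $v_2$ and $a'$ leaves $v_1$. No puncture is created, so $a\neq a'$ and the triple is aperiodic. The products $d_{a,i}d_{a',i}$ become the variables of the joined arc. Proposition~\ref{p:fusion} now gives the claim for the new surface.

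So $\LL(S)$ is admissible and satisfies~\eqref{eq:arcs}. For the sum of the triples $\bg^v$, the arrows go from $d_{a,i}$ to $d_{a',\gamma_v(i)}$, where $a$ arrives at $v$ and $a'$ leaves it. An oriented cycle would give a periodic point of some $\gamma_{v_m}\cdots\gamma_{v_1}$. Hence Theorem~\ref{t:twist} applies and proves (iii). There are $\sum_v(n-1-|\Gamma_1^v|)$ trees, which gives (i). Twists change neither $\A$ nor the nontrivial strings, which gives (ii). Finally, the vectors $b_k$ and $b_\alpha$ span the kernel of the grading by characters of $\prod_v\mathcal H_{\bg^v}$, which gives (iv).
\end{proof}

\section{Selected examples}\label{s:ex}
\subsection{The quantum group for $n=2$ and $n=3$}
Let $n=2$ and $K=K_\alpha$. Up to scalars, $D_1=K^{-1}$, $\varphi=EK^{-1}$ and $\varphi'=F$. The exchange relation has three terms and is the usual formula for the Casimir element $C$:
\[
\hat q^{\,2}EF=C-q^{-1}K-qK^{-1}.
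\]
Let $n=3$, and let $\Delta_{ij}$ be the quantum minor in rows $1,2$ and columns $i,j$. The triple for $\PP$ has one root, and $\varphi$ is proportional to $\Delta_{12}*t_{21}-q^a\Delta_{13}*t_{11}$ for a suitable $a$. Its reduction is the cubic $\det[e,Le,L^2e]$, up to sign.

\subsection{Surfaces with one marked point}
Let $S$ have genus $g$, $p$ punctures and one marked point. Then $\LL(S)$ is the graph algebra of~\cite{ags,br} that quantizes $\SL_n^{2g+p}$. Every BD triple is aperiodic. Theorem~\ref{t:main} therefore gives a generalized quantum cluster structure on $\LL(S,\bg)$ for each triple, with $p$ nontrivial strings and $(2g+p)(n^2-1)-p(n-1)-k_\bg$ mutable variables.

\end{document}
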